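\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BC}{\mathbb C} \nc{\BZ}{\mathbb Z} \nc{\BR}{\mathbb R}
\nc{\CE}{\mathcal E} \nc{\CF}{\mathcal F} \nc{\CJ}{\mathcal J}
\nc{\CK}{\mathcal K} \nc{\CO}{\mathcal O} \nc{\CP}{\mathcal P}
\nc{\CT}{\mathcal T} \nc{\CU}{\mathcal U} \nc{\CV}{\mathcal V}
\nc{\CW}{\mathcal W} \nc{\CY}{\mathcal Y} \nc{\CZ}{\mathcal Z}
\nc{\fh}{\mathfrak h} \nc{\fc}{\mathfrak c}
\nc{\ud}{{\underline d}} \nc{\bi}{\mathbf i} \nc{\sw}{\mathsf w}
\nc{\la}{\langle} \nc{\ra}{\rangle} \nc{\git}{/\!\!/}
\nc{\Hom}{\on{Hom}} \nc{\End}{\on{End}} \nc{\Ext}{\on{Ext}}
\nc{\MF}{\on{MF}} \nc{\Res}{\on{Res}} \nc{\Ch}{\on{Ch}}
\nc{\re}{\on{Re}} \nc{\im}{\on{Im}}

\begin{document}

\title{Braid group actions on derived categories of Laumon spaces}
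\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Laumon spaces resolve the singularities of Drinfeld Zastava in finite and affine type $A$. Finkelberg and Rybnikov predicted that the monodromy of their quantum connection comes from an action of the pure braid group on the equivariant derived category of coherent sheaves. We prove this by presenting a Laumon space as the critical locus of a potential on a symmetric quiver variety. The proof rests on a general theorem about an arbitrary potential on a quasi-symmetric representation of a connected reductive group admitting generic stability conditions: the analytic continuation of central charges along any path in the K\"ahler moduli space is given by window equivalences of categories of matrix factorizations. We also show that quantized Zastava can have infinite homological dimension.
\end{abstract}
\maketitle

\section{Introduction}

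\subsection{}
The based maps of degree $\ud$ from the projective line to the flag variety of $\mathfrak{sl}_n$, or of $\widehat{\mathfrak{sl}}_n$, form an open subset of the smooth {\em Laumon space} $\CP_\ud$, a resolution of the Drinfeld Zastava space. In the finite case the equivariant quantum connection of $\CP_\ud$ is the Casimir connection on a weight space of the universal Verma module (see~\cite{fffr}, where the proof is attributed to A.~Negu\c t). Its monodromy is thus a representation of the pure braid group. Finkelberg and Rybnikov~\cite[1.3 and Section~5]{fr} predicted that this representation comes from an action on the equivariant derived category of $\CP_\ud$, and they quantized Zastava with this aim in view.

They considered two constructions of the action. Variation of stability for the chainsaw quiver breaks down, since the other quotients can be singular. Quantization in characteristic $p$ led them to a chain of conjectures, one of which turns out to be false (Proposition~\ref{gldim}).

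\subsection{}
We construct the action for finite and affine Laumon spaces of all degrees, and we prove that it lifts the monodromy of the quantum connection (Theorem~\ref{main}). The identification with the Casimir connection is not used.

We add to the chainsaw quiver a Lagrange multiplier for each relation. The enlarged quiver is symmetric, and $\CP_\ud$ becomes the critical locus of a potential on a smooth variety. When the stability condition changes, the critical locus may become singular. However, the ambient variety stays smooth, and its category of matrix factorizations stays equivalent to the derived category of $\CP_\ud$. Only the walls orthogonal to roots affect the critical locus, and this produces the braid group.

\subsection{}
The comparison with monodromy holds in much greater generality. Theorem~\ref{general} establishes it for any potential on a {\em quasi-symmetric} representation of a connected reductive group, in all generic phases at once. Theorem~\ref{zero} restates it for zero loci in terms of quasimap $I$-functions. This is Kontsevich's monodromy conjecture for this class of nonabelian models. No symplectic form is required.

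The equivalences we use are the window equivalences of Halpern-Leistner and Sam~\cite{hls}, based on~\cite{sv1}. They constructed the action of the fundamental groupoid for zero potential and for hyperk\"ahler quotients, and Section~\ref{windows} adapts their construction. Symmetric quivers with potential are a familiar substitute for Nakajima varieties, see e.g.~\cite{cozz}. For {\em abelian} groups, derived equivalences were compared with analytic continuation in~\cite{bh,cij}, then by \v Spenko and Van den Bergh~\cite{sv2} for quasi-symmetric tori, and by Aleshkin and Liu~\cite{al} in the presence of a potential. Grassmann flops were treated in~\cite{psw} by passing to the maximal torus, as we do. For Nakajima varieties, the comparison with the equivalences coming from characteristic $p$ was announced by Bezrukavnikov and Okounkov~\cite{o}; see also~\cite{wc} for windows in that setting. Our main analytic tool is the hemisphere integral. The idea that its convergence singles out a window comes from physics~\cite{hr,ehkr}.

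\subsection{}
By an action of a group on a category we mean a homomorphism to the group of isomorphism classes of autoequivalences, and similarly for groupoids. Higher coherences are not discussed. We write $\bi=\sqrt{-1}$.

\section{Laumon spaces as critical loci}

\subsection{The chainsaw quiver}
\label{chainsaw}
Fix $n\geq2$ and $\ud=(d_l)_{l\in\BZ/n\BZ}$. In the {\em finite} case $d_0=0$ and $I=\{1,\ldots,n-1\}$; in the {\em affine} case $I=\BZ/n\BZ$. We assume $d_l>0$ for $l\in I$, since otherwise $\CP_\ud$ is a product of smaller finite Laumon spaces. Put $V_l=\BC^{d_l}$, $G=\prod_lGL(V_l)$, and
$$M=\bigoplus_l\bigl(\End V_l\oplus\Hom(V_l,V_{l+1})\oplus V_l\oplus V_l^*\bigr),\qquad E=\bigoplus_l\Hom(V_l,V_{l+1}).$$
Define $\mu\colon M\to E$ by
$$\mu(A_\bullet,B_\bullet,p_\bullet,q_\bullet)=(A_{l+1}B_l-B_lA_l+p_{l+1}q_l)_l.$$
By~\cite[2.3]{fr}, $\CP_\ud=\mu^{-1}(0)^{ss}/G$. Here semistability refers to the character $\theta=\prod_l\det_l$, and means that the vectors $p_l$ generate $V_\bullet$. By~\cite[Corollary~2.12]{fr}, $\mu^{-1}(0)$ is a reduced irreducible complete intersection.

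Let $T$ be the torus rescaling $A_l,B_l,p_l,q_l$ with weights $\epsilon,b_l,u_l,v_l$, subject to $b_l+\epsilon=u_{l+1}+v_l$ for $l,l+1\in I$. It has the same image in $\on{Aut}\CP_\ud$ as the torus $\mathbf T$ of~\cite{fr}. (The functors below are defined equally well for any torus mapping to $T$, such as $\mathbf T$.) The $T$-fixed points are finite in number, and are distinguished by the characters of the tautological bundles $V_l$. By localization, tautological classes therefore span the localized equivariant $K$-theory and cohomology of $\CP_\ud$.

\subsection{Central charges}
\label{charges}
Write $X=\CP_\ud$, and let $D^b_T(X)$ be the equivariant derived category of coherent sheaves. Equivariant integrals are defined by localization. We evaluate them at a small generic point $a\in\on{Lie}T$ at which all the weights of $M$ have positive real part. Put $\Ch=\sum_k(2\pi\bi)^k\on{ch}_k$, and let $\widehat\Gamma_X$ be the characteristic class of $TX$ attached to the function $\Gamma(1+x)$.

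Let $S(\tau,z)$, $\tau\in H^*_T(X)$, be Givental's operator. Thus $z\partial_\phi S(\psi)=S(\phi*_\tau\psi)$, and $S(1)$ is the $J$-function. Following~\cite{i}, we attach to $\CF\in D^b_T(X)$ the flat section
$$\psi\mapsto\int_X\widehat\Gamma_X\Ch(\CF)\,S(\tau,-1)\psi$$
of the quantum connection, cohomology being identified with its dual. Its value at $\psi=1$ is denoted by $\CJ(\CF;\tau)$.

We continue flat sections in the frame provided by quasimaps. Let $H\subset G$ be a maximal torus with Lie algebra $\fh$ and Weyl group $W$. We view $\sigma\in\fh$ as the collection of tautological Chern roots, so that $f\in\BC[\fh]^W$ defines a class on $X$. For $s\in(\fh^*)^W$ write $\la s,\sigma\ra=\sum_ls_lc_1(V_l)$ and $y_l=e^{s_l}$. Let $I_f(s,z)=e^{\la s,\sigma\ra/z}(f+O(y))$ be the quasimap $I$-function with insertion $f$; a formula is recalled in~(\ref{I}). Then
\begin{equation}
\label{birk}
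I_f(s,z)=S(\tau(s),z)\,P_f(y,z),
\end{equation}
where $\tau(s)=\la s,\sigma\ra+O(y)$ is the {\em mirror map}, and $P_f=f+O(y)$ is a formal power series in $y$ with coefficients polynomial in $z$.

Indeed, localization on the graph space gives such a factorization with the quasimap operator $S^{0+}$ in place of $S$ (\cite[Theorem~5.4.1]{ck1}, \cite[Section~4]{ck2}). Since $\mu^{-1}(0)$ is a complete intersection and $X^T$ is finite, \cite[Theorem~7.3.1]{ck1} says that $S^{0+}(1)$ and $S(1)$ agree after a formal change of the variable in $H^*_T(X)$. Differentiating in this variable, we see that the two operators differ by a right factor independent of $z$.

Thus the {\em central charges}
\begin{equation}
\label{charge}
\CZ_f(\CF;s)=\int_X\widehat\Gamma_X\Ch(\CF)\,I_f(s,-1)
\end{equation}
give all the coordinates of the flat section of $\CF$, pulled back by the mirror map, in a frame chosen among the $P_f$. By the monodromy of the quantum connection we mean the monodromy of these functions. In the finite case we will also dispense with the frame and the mirror map. There the classes $c_1(V_l)$ generate the localized cohomology~\cite{fffr}, so the flat section is determined by $\CJ(\CF;\tau)$ alone.

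We set
$$\CK_\ud=\{y\in(\BC^*)^I:\ (-y)^\beta\ne1\text{ for all }0<\beta\leq\ud\},$$
with the base point $(-\varepsilon,\ldots,-\varepsilon)$, $0<\varepsilon\ll1$. Let $\mathsf B$ be a small ball around $(-1,\ldots,-1)$, joined to the base point by a real segment.

\begin{thm}
\label{main}
a) There is an action $\gamma\mapsto\Phi_\gamma$ of $\pi_1(\CK_\ud)$ on $D^b_T(\CP_\ud)$ with the following property. The series $\CZ_f(\CF)$ converge near the base point and continue along every path in $\CK_\ud$, and the continuation along a loop $\gamma$ is $\CZ_f(\Phi_\gamma\CF)$. The loop around $y_l=0$ acts by tensoring with $\det V_l^{-1}$. The action preserves the subcategory of complexes supported where all the $A_l$ are nilpotent.

b) The action of $\pi_1(\mathsf B\cap\CK_\ud)$ factors through the fundamental group of the complement in $\BC^I$ to the hyperplanes $\beta^\perp$, where $\beta\leq\ud$ is a positive root. Hence the pure braid group acts on $D^b_T(\CP_\ud)$ in the finite case, and the pure affine braid group acts in the affine case.

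c) In the finite case put
$$\tau_\zeta=\sum_{l=2}^{n-1}\log\frac{\zeta_{l-1}-\zeta_l}{\zeta_{l+1}-\zeta_l}\cdot c_1(V_l).$$
The functions $\CJ(\CF;\tau_\zeta)$ continue along every path in the space $\on{Conf}_n$ of distinct points $\zeta_1,\ldots,\zeta_n\in\BC$. After a twist of the action of b) by characters of $T$, the continuation along a pure braid $\gamma$ is $\CJ(\Phi_\gamma\CF;\tau_\zeta)$.
\end{thm}

The subcategory in a) is the one considered in~\cite[5.8]{fr}. The theorem is proved in Section~\ref{proof}.

\subsection{Examples}

\subsubsection{$\on{SL}(2)$}
For $n=2$ and $\ud=(0,1)$ we have $\CP_\ud=\mathbb A^2$ and
$$\CZ_1(\CO)=\Gamma(\epsilon)\Gamma(u_1+v_1)\,y^{u_1}(1+y)^{-u_1-v_1}.$$
The generator of the pure braid group goes around $y=-1$, and multiplies this function by the value of a character of $T$.

\subsubsection{$\on{SL}(3)$}
For $n=3$ and $\ud=(0,1,1)$ the space $\CP_\ud$ is the product of a line and the resolved conifold. The ratio $(\zeta_1-\zeta_2)/(\zeta_3-\zeta_2)$ maps $\on{Conf}_3$ onto $\mathbb P^1\setminus\{0,1,\infty\}$, the K\"ahler moduli space of the Atiyah flop.

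\subsection{The potential}
\label{potential}
Write an element of $E^*$ as a collection of maps $C_l\colon V_{l+1}\to V_l$. On the self-dual representation $N=M\oplus E^*$ of $G$ consider the function
$$\sw=\sum_l\on{Tr}C_l(A_{l+1}B_l-B_lA_l+p_{l+1}q_l).$$
Its critical points are given by $\mu=0$ and
\begin{equation}
\label{crit}
C_lA_{l+1}=A_lC_l,\qquad C_lB_l=B_{l-1}C_{l-1},\qquad C_lp_{l+1}=0,\qquad q_lC_l=0.
\end{equation}

\begin{prop}
\label{critical}
a) For $\theta=\prod_l\det_l$, every semistable critical point of $\sw$ has $C_\bullet=0$.

b) If $0<\beta\leq\ud$ is not proportional to a root, then there are generic stability conditions on the two sides of $\beta^\perp$ with the same semistable critical points.
\end{prop}

\begin{proof}
a) By~(\ref{crit}), $\on{Ker}C_\bullet$ contains the vectors $p_l$ and is stable under $A_\bullet,B_\bullet,C_\bullet$. By semistability it is all of $V_\bullet$.

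b) We adapt~\cite[Proposition~5.3]{fr}. Choose $\theta_0\in\beta^\perp$ orthogonal to no $0<\beta'\leq\ud$ except those proportional to $\beta$. It suffices to show that every $\theta_0$-semistable critical point is stable, for then a small perturbation of $\theta_0$ changes nothing.

View a critical point as a representation of a quiver with relations, with one extra vertex of dimension $1$ for the framing. If it is strictly semistable, it has a stable Jordan--H\"older factor $L$ vanishing at the extra vertex. The dimension vector $\beta'$ of $L$ is orthogonal to $\theta_0$, hence proportional to $\beta$. On $L$ we have $p_\bullet=q_\bullet=0$, so $A_\bullet$ is an endomorphism of $L$, hence a scalar. Thus $(B_\bullet,C_\bullet)$ makes $L$ a module over the preprojective algebra with $\End L=\BC$. The formula $\dim\Ext^1(L,L)=2\dim\End L-(\beta',\beta')$ of~\cite[Lemma~1]{cb} gives $(\beta',\beta')\leq2$. So $\beta'$ is a root, a contradiction.
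\end{proof}

\section{Windows}
\label{windows}

\subsection{Quasi-symmetric representations}
\label{qs}
In this section and the next, $G$ is any connected reductive group, with maximal torus $H$ of rank $r$, weight lattice $P$, and Weyl group $W$. The letter $\alpha$ runs over all the roots, and $\rho$ is the half-sum of the positive ones. Put $\fc=P^W\otimes\BR$. Let $\widetilde T$ be a torus with a nontrivial character $\kappa$, and let $T=\on{Ker}\kappa$. Let $N$ be a representation of $G\times\widetilde T$, and let $\sw$ be a $G$-invariant polynomial on $N$ of weight $\kappa$, possibly zero.

Denote by $\chi_j$ the $H$-weights of $N$, with multiplicities. Let $\Sigma$ be the finite set of primitive cocharacters of $H$ orthogonal to a hyperplane spanned by weights. We assume:
\begin{itemize}
\item the $\chi_j$ span $P_\BR$, and those lying on any given line add up to zero;
\item no $\lambda\in\Sigma$ vanishes on $\fc$.
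\end{itemize}
A rational $\theta\in\fc$ is {\em generic} if $\la\theta,\lambda\ra\neq0$ for all $\lambda\in\Sigma$. The semistable locus $N^{ss}_\theta$ is the set where some equivariant polynomial map $N\to\BC_{k\theta}$, $k>0$, does not vanish. Its complement is the union of the Kempf--Ness strata. Each stratum is attached to a cocharacter $\lambda$ with $\la\theta,\lambda\ra<0$. The proper map $G\times_{P_\lambda}N_{\lambda\geq0}\to N$, where $P_\lambda$ is the parabolic subgroup of $\lambda$, has the closure of the stratum as its image, and is an isomorphism over the stratum.

Put
$$n_\lambda=\tfrac12\sum_j|\la\chi_j,\lambda\ra|,\qquad\eta_\lambda=n_\lambda-\tfrac12\sum_\alpha|\la\alpha,\lambda\ra|=n_\lambda-2\max_{w\in W}\la w\rho,\lambda\ra.$$
The zonotope $\Delta=\frac14\sum_j[-\chi_j,\chi_j]$ has support function $n_\lambda/2$, and the normals to its facets lie in $\Sigma$. Hence
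$$\nabla:=\{\nu:\la\nu,\lambda\ra\leq\eta_\lambda/2\text{ for all }\lambda\}=\bigcap_{w\in W}(\Delta-w\rho)$$
is cut out by the inequalities with $\lambda\in\Sigma$. The hyperplanes $\la\delta,\lambda\ra\in\eta_\lambda/2+\BZ$, $\lambda\in\Sigma$, divide $\fc$ into open {\em alcoves}. If $\delta$ lies in an alcove, then the lattice points of $\delta+\nabla$ are interior points, and they depend only on the alcove.

We use the following theorem of~\cite[Theorem~3.2]{hls}. Let $\delta$ lie in an alcove and let $\theta$ be generic. Let $\CT$ be the sum of the bundles $U\otimes\CO_N$ over the irreducible representations $U$ of $G$ with weights in $\delta+\nabla$. Then $\CT$ restricts to a tilting generator on the stack $N^{ss}_\theta/G$, with the same endomorphism algebra $\Lambda$ as on $N/G$. The algebra $\Lambda$ has finite global dimension~\cite{hls,sv1}.

\subsection{Factorizations}
\label{mf}
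For an invariant open subset $N'\subset N$ let $\MF(N')$ be the absolute derived category of $G\times\widetilde T$-equivariant coherent factorizations $\CE_1\to\CE_0\to\CE_1\otimes\kappa$ of $\sw$. Restriction to an open subset containing all the critical points of $\sw|_{N'}$ is an equivalence~\cite{pv}. We put $[\CE]=[\CE_0]-[\CE_1]\in K_{G\times T}(N')$.

The {\em window} $\CW_\delta\subset\MF(N)$ is the full subcategory of factorizations whose components are direct summands of bundles $U\otimes\CO_N$, where $U$ is a representation of $G\times\widetilde T$ with $H$-weights in $\delta+\nabla$.

\begin{prop}
\label{window}
Let $\delta,\delta'$ lie in alcoves, and let $\theta$ be generic.

a) If $\delta-\delta'\in\BR_{\geq0}\theta$, then restriction to $N^{ss}_\theta$ preserves $\Hom(\CE',\CE)$ for $\CE'\in\CW_{\delta'}$ and $\CE\in\CW_\delta$.

b) The restriction $r_{\delta,\theta}\colon\CW_\delta\to\MF(N^{ss}_\theta)$ is an equivalence.

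c) The class $[\CE]$ of $\CE\in\MF(N^{ss}_\theta)$ depends only on its isomorphism class.
\end{prop}

\begin{proof}
a) By Teleman's theorem~\cite{t}, the bundle $U\otimes\CO$ has the same invariant cohomology on $N$ and on $N^{ss}_\theta$ if, for each Kempf--Ness cocharacter $\lambda$, the $\lambda$-weights of $U$ are less than $\eta_\lambda$. For lattice points $\nu\in\delta+\nabla$ and $\nu'\in\delta'+\nabla$ we have
$$\la\nu-\nu',\lambda\ra<\eta_\lambda+\la\delta-\delta',\lambda\ra\leq\eta_\lambda.$$
So the theorem applies to every term of the complex $\mathcal{H}om(\CE',\CE)$.

b) The functor is fully faithful by a). For essential surjectivity we use the usual tilting argument. Let $\CE\in\MF(N^{ss}_\theta)$, and let $\check C^\bullet$ be its \v Cech resolution for a finite invariant affine cover. Then $\Hom(\CT,\check C^\bullet)^G$ is a bounded complex of $\widetilde T$-graded factorizations of $\sw$ over $\Lambda$, with finitely generated cohomology. Take a projective resolution of this complex in the abelian category of such factorizations, and truncate it far to the left. Since $\Lambda$ has finite global dimension, we get a quasi-isomorphism $R^\bullet\to\Hom(\CT,\check C^\bullet)^G$, where $R^\bullet$ is a bounded complex of factorizations with finitely generated projective components. As $\CT$ is a tilting generator, $\CT\otimes_\Lambda R^\bullet\to\check C^\bullet$ is a quasi-isomorphism on each component. Hence the totalization $\widetilde\CE\in\CW_\delta$ of $\CT\otimes_\Lambda R^\bullet$ restricts to $\CE$.

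c) The construction in b) shows that $[\widetilde\CE]$ restricts to $[\CE]$. The object $\widetilde\CE$ is determined up to homotopy equivalence by the isomorphism class of $\CE$. Its class in $K_{G\times T}(N)=R(G\times T)$ is the Euler characteristic of its fiber at $0$, which is a homotopy invariant.
\end{proof}

\subsection{The K\"ahler moduli space}
\label{kahler}
Write each nonzero $\chi_j$ as $c_j>0$ times a primitive vector, and put $t_0=\sum_j\chi_j\log c_j\in\fc$. We write points of $\fc_\BC$ as $t=t_0-\xi+2\pi\bi\delta$ with $\xi,\delta\in\fc$. Let $\widetilde\CK\subset\fc_\BC$ be the complement to the hyperplanes
\begin{equation}
\label{walls}
\la t-t_0,\lambda\ra\in2\pi\bi(\eta_\lambda/2+\BZ),\qquad\lambda\in\Sigma.
\end{equation}
It contains two families of convex open sets: $\CU_\delta$, where $\im t/2\pi$ lies in the alcove of $\delta$, and $\CV_\theta$, where $\xi$ has the same signs on $\Sigma$ as a generic $\theta$. Every $\CU_\delta$ meets every $\CV_\theta$. So there is a well defined class of paths $[\delta\to\delta']_\theta$ going from $\CU_\delta$ to $\CU_{\delta'}$ through $\CV_\theta$.

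For adjacent alcoves, call this path a {\em positive crossing} if $\theta$ points from $\delta'$ to $\delta$ across the common wall. Its class does not depend on the choice of such $\theta$. By Salvetti's theorem~\cite{s}, the fundamental groupoid of $\widetilde\CK$ is generated by the positive crossings. The relations identify the two minimal galleries from an alcove to the opposite one around a face of codimension $2$.

\begin{prop}
\label{groupoid}
a) To a homotopy class $\gamma$ of paths in $\widetilde\CK$ from $\CV_\theta$ to $\CV_{\theta'}$ one can attach an equivalence $\Phi_\gamma\colon\MF(N^{ss}_\theta)\to\MF(N^{ss}_{\theta'})$, compatibly with composition. Paths in $\CV_\theta$ go to the identity, and paths in $\CU_\delta$ go to $r_{\delta,\theta'}r_{\delta,\theta}^{-1}$.

b) Suppose that generic $\theta_+,\theta_-$ lie on opposite sides of $\lambda^\perp$ and have the same semistable critical points. Then the small loops around the hyperplanes~(\ref{walls}) parallel to $\lambda^\perp$ act trivially.
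\end{prop}

\begin{proof}
a) It suffices to see that
$$[\delta\to\delta']_\theta\mapsto\Phi^\theta_{\delta'\delta}:=r_{\delta',\theta}^{-1}r_{\delta,\theta}$$
defines a representation of the fundamental groupoid. For a positive crossing we may take $\delta=\delta_0+\varepsilon\theta$ and $\delta'=\delta_0-\varepsilon\theta$, with $\delta_0$ a general point of the common facet. By Proposition~\ref{window}.a), $\Phi^\theta_{\delta'\delta}\CE$ represents the functor $\Hom_{\MF(N)}(-,\CE)$ on $\CW_{\delta'}$. So $\Phi^\theta_{\delta'\delta}$ does not depend on $\theta$.

For fixed $\theta$ we have $\Phi^\theta_{\delta''\delta'}\Phi^\theta_{\delta'\delta}\simeq\Phi^\theta_{\delta''\delta}$. Given opposite alcoves $\delta,\delta''$ around a face, choose $\theta$ close to $\delta-\delta''$. Then all the crossings in both minimal galleries are positive for this $\theta$, and both products equal $\Phi^\theta_{\delta''\delta}$. This verifies the relations. The formula for an arbitrary $[\delta\to\delta']_\theta$ follows by cutting it into positive crossings and their inverses.

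b) Such a loop is conjugate to $[\delta\to\delta']_{\theta_+}$ followed by $[\delta'\to\delta]_{\theta_-}$, for adjacent alcoves. Both categories $\MF(N^{ss}_{\theta_\pm})$ restrict equivalently to $N^{ss}_{\theta_+}\cap N^{ss}_{\theta_-}$. Hence $\Phi^{\theta_+}_{\delta'\delta}\simeq\Phi^{\theta_-}_{\delta'\delta}$.
\end{proof}

Tensoring with $\nu\in P^W$ takes $\CW_\delta$ to $\CW_{\delta+\nu}$ and commutes with restrictions. So the fundamental group of $\CK=\widetilde\CK/2\pi\bi P^W$ acts on $\MF(N^{ss}_\theta)$: a path $\gamma$ from $t\in\CV_\theta$ to $t+2\pi\bi\nu$ acts by $\Phi_\gamma(-)\otimes\BC_{-\nu}$.

\section{Monodromy}

\subsection{Residues}
\label{residues}
We assume now that there is $a\in\on{Lie}\widetilde T$ with $\kappa(a)=1$ at which all the weights $a_j$ of $N$ have positive real part, and we fix it. Note that $e^{2\pi\bi a}\in T$. Put $D_j(\sigma)=a_j+\la\chi_j,\sigma\ra$ for $\sigma\in\fh$.

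We consider meromorphic functions on $\fh$ with poles on the hyperplanes $D_j\in\BZ_{\leq0}$. The weights $\chi_j$ of the hyperplanes through a point $\sigma_0$ are all negative on $\re\sigma_0$. So the Jeffrey--Kirwan residue $\Res^\theta_{\sigma_0}$ is defined for generic $\theta$, see~\cite{bv}. It is the linear functional on germs determined by the following rule. Let $\phi$ be a holomorphic germ divided by a monomial in linearly independent forms $\la\chi_j,\sigma-\sigma_0\ra$, $j\in J$. If $\theta$ lies in the cone spanned by $\chi_J$ (which is then a basis), the residue is the iterated residue in these coordinates, divided by $|\det\chi_J|$. Otherwise it is zero.

Let $\phi$ be a product of functions $(D_j+m)^{-1}$, $m\in\BZ_{\geq0}$, integrable on $\bi\fh_\BR$. If $\xi\in P_\BR$ has the same signs on $\Sigma$ as $\theta$, then
\begin{equation}
\label{laplace}
\int_{\bi\fh_\BR}\phi\,e^{\la\xi,\sigma\ra}\frac{d\sigma}{(2\pi\bi)^r}=\sum_{\sigma_0}\Res^\theta_{\sigma_0}\phi\,e^{\la\xi,\sigma\ra}.
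\end{equation}
Indeed, expand $\phi$ in partial fractions whose denominators have independent linear parts. If these do not span, the Fourier transform of the fraction is supported on a hyperplane missing $\xi$. If they span, the formula is a product of one-dimensional ones.

\subsection{The series}
\label{series}
For $F\in R(G\times T)$, $f\in\BC[\fh]^W$ and $t\in\fc_\BC$ we set
$$\omega_f(F;t)=\frac1{|W|}\frac{\prod_j\Gamma(D_j(\sigma))}{\prod_\alpha\Gamma(\la\alpha,\sigma\ra)}\,F(e^{2\pi\bi\sigma},e^{2\pi\bi a})\,f(\sigma)\,e^{-\la t,\sigma\ra},$$
$$Z^\theta_f(F;t)=\sum_{\sigma_0}\Res^\theta_{\sigma_0}\omega_f(F;t).$$
For $\CE\in\MF(N^{ss}_\theta)$ we put $Z^\theta_f(\CE)=Z^\theta_f(F)$, where $F$ is any lift of $[\CE]$ to $R(G\times T)$. Lemma~\ref{vanish} shows that the choice of the lift does not matter.

\begin{thm}
\label{general}
For generic $\theta$, the series $Z^\theta_f(\CE;t)$ converges when $-\re t$ lies in a suitable translate of an open cone containing $\theta$. Its sum continues holomorphically along every path in $\widetilde\CK$. The continuation along a path $\gamma$ from $\CV_\theta$ to $\CV_{\theta'}$ is $Z^{\theta'}_f(\Phi_\gamma\CE;t)$.
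\end{thm}

Since $Z^\theta_f(\CE;t+2\pi\bi\nu)=Z^\theta_f(\CE\otimes\BC_{-\nu};t)$, the corresponding statement for loops in $\CK$ follows. We start the proof with the maximal torus.

\subsection{The integral for the torus}
For $t\in\fh^*$ put $\varphi(t)=\prod_j\Gamma(D_j)\,e^{-\la t,\sigma\ra}$ and
$$\Psi(t)=\int_{\bi\fh_\BR}\varphi(t)\,\frac{d\sigma}{(2\pi\bi)^r}.$$
Up to a power of $|v|$, the function $|\Gamma(x+\bi v)|$ decays as $e^{-\pi|v|/2}$. So $\Psi$ is holomorphic in the tube $\im t\in2\pi\on{Int}\Delta$. The next proposition is in the spirit of the known theory of GKZ systems, cf.~\cite{k,sv2,al}. We prove it because a potential forces the $a_j$ to be resonant.

\begin{prop}
\label{torus}
a) There is a translate $\Omega\subset P_\BR$ of an open convex cone containing $\theta$ such that $\sum_{\sigma_0}\Res^\theta_{\sigma_0}\varphi(t)$ converges absolutely and locally uniformly for $-\re t\in\Omega$. The sum equals $\Psi(t)$ where both are defined.

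b) The germs of $\Psi$ continue along every path avoiding the hyperplanes $\la t-t_0,\lambda\ra\in2\pi\bi(n_\lambda/2+\BZ)$, $\lambda\in\Sigma$.
\end{prop}

\begin{proof}
a) The letter $C$ denotes various constants. A point $\sigma_0$ contributes only if $D_j(\sigma_0)=-m_j\in\BZ_{\leq0}$ for $j\in J$, where $\chi_J$ is a basis whose cone contains $\theta$. Such points lie in finitely many cosets of the cocharacter lattice. For $\xi$ in a narrow cone around $\theta$ they satisfy $\la\xi,\re\sigma_0\ra\leq-c|\xi|\sum_{j\in J}m_j$ with $c>0$.

By periodicity, there is $\varepsilon>0$ such that the $\varepsilon$-ball around $\sigma_0$ meets only those hyperplanes $D_j\in\BZ$ which pass through $\sigma_0$. Multiply each $\Gamma(D_j)$ having a pole at $\sigma_0$ by $\la\chi_j,\sigma-\sigma_0\ra$. By Stirling's formula and the reflection formula, the $j$-th factor is then bounded on the ball by $C^{1+|x_j|}(1+|x_j|)^{x_j}$, where $x_j=\re D_j(\sigma_0)$. The sum $\sum_jx_j$ is constant because $\sum_j\chi_j=0$, and
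$$\Bigl|x_j\log\frac{1+|x_j|}{1+|\sigma_0|}\Bigr|\leq C(1+|\sigma_0|).$$
So the product of the factors is at most $C^{1+|\sigma_0|}$. The residue is obtained by applying to the regularized $\varphi(t)$ one of finitely many differential operators with constant coefficients. Cauchy's estimates now give the convergence for $\xi=-\re t$ far enough in the cone.

To compute the sum, replace $\Gamma$ by its Gauss approximation
$$\Gamma_m(x)=\frac{m!\,m^x}{x(x+1)\cdots(x+m)}=\Gamma(x)h_m(x),\qquad h_m(x)=\frac{m!\,m^x}{\Gamma(m+x+1)}.$$
Since $\sum_j\chi_j=0$, the product $\prod_j\Gamma_m(D_j)$ is a rational function. So~(\ref{laplace}) applies for real $t\in-\Omega$. We let $m\to\infty$ on both sides, using that the entire functions $h_m$ tend to $1$ locally uniformly.

On the left, for fixed $x>0$ and $m\geq k$,
$$|\Gamma_m(x+\bi v)|=\Gamma_m(x)\prod_{i=0}^m\Bigl(1+\frac{v^2}{(x+i)^2}\Bigr)^{-1/2}\leq C_k(1+|v|)^{-k}.$$
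Hence the integrals tend to $\Psi(t)$.

On the right, only the points with $m_j\leq m$ for $j\in J$ contribute, and near them all $|D_j|\leq Cm$. In this range, and for bounded $\im x$, we have $|h_m(x)|\leq C^{1+|x|}$ uniformly in $m$. Indeed, $h_m$ is bounded for $\re x\geq-m$. For $\re x=-k<-m$ the reflection formula gives
$$|h_m(x)|\leq C\,m!\,\Gamma(k-m+1)\,m^{-k}\leq C\bigl((k+1)/m\bigr)^{k-m}.$$
So, after moving $\Omega$ further out, the sums are dominated by a convergent series and tend to $\sum\Res^\theta\varphi(t)$. This proves the equality for real $t$. It extends to the common domain, which is convex.

b) Fix $\lambda\in\Sigma$ and put $k_j=\la\chi_j,\lambda\ra$. Let
$$R_\pm(\sigma)=\prod_{\pm k_j>0}D_j(D_j+1)\cdots(D_j+|k_j|-1).$$
The shift $\sigma\mapsto\sigma-\lambda$ takes $R_+\prod_j\Gamma(D_j)$ to $R_-\prod_j\Gamma(D_j)$, and the first function has no poles with $\re\sigma\in-[0,1]\lambda$. Moving the contour, we get
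\begin{equation}
\label{gkz}
R_+(-\partial_t)\Psi=e^{\la t,\lambda\ra}R_-(-\partial_t)\Psi.
\end{equation}
Both operators have order $n_\lambda$. By quasi-symmetry, the leading terms of $R_+$ and $R_-$ contain the linear form of each line of weights to the same power. So the symbol of~(\ref{gkz}) is a nonzero constant times
$$\bigl(e^{\la t_0,\lambda\ra}-(-1)^{n_\lambda}e^{\la t,\lambda\ra}\bigr)\prod_{k_j>0}\la\chi_j,\sigma\ra^{k_j}.$$
Given $0\neq\sigma\in\fh$, the weights vanishing on $\sigma$ lie in some hyperplane $\lambda^\perp$ with $\lambda\in\Sigma$. For this $\lambda$ the last product is nonzero. Thus away from the hyperplanes of b) the characteristic variety of the system~(\ref{gkz}) lies in the zero section. The system is a flat connection there, and its solutions continue along all paths.
\end{proof}

\begin{lem}
\label{vanish}
If $F\in R(G\times T)$ restricts to zero in $K_{G\times T}(N^{ss}_\theta)$, then all the residues $\Res^\theta_{\sigma_0}\omega_f(F;t)$ vanish.
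\end{lem}

\begin{proof}
The class $F$ comes from the unstable locus. By induction on the Kempf--Ness strata (cf.~\cite{es}), it is a sum of direct images from the varieties $G\times_{P_\lambda}N_{\lambda\geq0}$ with $\la\theta,\lambda\ra<0$. Such a direct image has the character
$$\sum_{w\in W/W_\lambda}w\left(F'\,\frac{\prod_{\la\chi_j,\lambda\ra<0}(1-e^{-2\pi\bi D_j})}{\prod_{\la\alpha,\lambda\ra<0}(1-e^{-2\pi\bi\la\alpha,\sigma\ra})}\right),\qquad F'\in R(P_\lambda\times T).$$
Substitute one term into $\omega_f$. Its denominator is cancelled by the factors $1/(\Gamma(x)\Gamma(-x))=-x\sin(\pi x)/\pi$, where $x=\la\alpha,\sigma\ra$. Its numerator cancels all the poles of $\Gamma(D_j)$ with $\la\chi_j,w\lambda\ra<0$. The remaining weights are nonnegative on $w\lambda$, while $\la\theta,w\lambda\ra<0$. So no cone spanned by them contains $\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{general}}
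By the Weyl denominator formula,
$$\prod_\alpha\Gamma(\la\alpha,\sigma\ra)^{-1}=\on{const}\cdot\,\varpi(\sigma)\sum_{w\in W}(-1)^{\ell(w)}e^{2\pi\bi\la w\rho,\sigma\ra},\qquad\varpi=\prod_{\alpha>0}\alpha.$$
Hence there are constants $c_{\nu,w}$, indexed by the $H$-weights $\nu$ of $F$ and by $w\in W$, such that
$$\omega_f(F;t)=\sum_{\nu,w}c_{\nu,w}\,\bigl((f\varpi)(-\partial)\varphi\bigr)\bigl(t-2\pi\bi(\nu+w\rho)\bigr).$$
So $Z^\theta_f(F;t)$ converges for $-\re t\in\Omega$ and all $\im t$, by Proposition~\ref{torus}.a).

Now let $\widetilde\CE\in\CW_\delta$ and $F=[\widetilde\CE]$. For $t\in\CU_\delta$ all the points $\im t/2\pi-\nu-w\rho$ lie in $\on{Int}\Delta$, by~\ref{qs}. Thus the hemisphere integral
$$Z_f(\widetilde\CE;t)=\int_{\bi\fh_\BR}\omega_f(F;t)\frac{d\sigma}{(2\pi\bi)^r}=\sum_{\nu,w}c_{\nu,w}\,\bigl((f\varpi)(-\partial)\Psi\bigr)\bigl(t-2\pi\bi(\nu+w\rho)\bigr)$$
is holomorphic on $\CU_\delta$. By Proposition~\ref{torus}.a), {\em for every generic $\theta$} it coincides with $Z^\theta_f(r_{\delta,\theta}\widetilde\CE;t)$ far out in $\CU_\delta\cap\CV_\theta$.

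We have $n_\lambda/2+\la\nu+w\rho,\lambda\ra\equiv\eta_\lambda/2\pmod\BZ$. So by Proposition~\ref{torus}.b) the integral continues along every path in $\widetilde\CK$. Every $\CE$ is isomorphic to some $r_{\delta,\theta}\widetilde\CE$, so the same holds for $Z^\theta_f(\CE)$, by Proposition~\ref{window}.c) and Lemma~\ref{vanish}.

Moreover, the continuation of $Z^\theta_f(\CE)$ through $\CU_\delta$ to $\CV_{\theta'}$ is $Z^{\theta'}_f(r_{\delta,\theta'}r^{-1}_{\delta,\theta}\CE)$. By~\ref{kahler}, every path is homotopic to a composition of paths in the sets $\CU_\delta$ and $\CV_\theta$. It remains to apply Proposition~\ref{groupoid}.a). \qed

\subsection{Zero loci}
\label{loci}
Let $T$ be a torus, and let $\mu\colon M\to E$ be an equivariant polynomial map of representations of $G\times T$. Put $N=M\oplus E^*$ and $\sw(m,c)=\la c,\mu(m)\ra$. Let $\widetilde T=T\times\BC^*$, where $\BC^*$ dilates $E^*$, and let $\kappa$ be the second projection. We set $X=\mu^{-1}(0)^{ss}_\theta/G$, and assume:

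(i) $N$ satisfies the conditions of~\ref{qs}, and $\theta$ is generic;

(ii) $H$ acts freely on its own semistable locus in $M$, and every $G$-semistable critical point of $\sw$ has $c=0$;

(iii) some cocharacter of $T$ has only positive weights on $M$, and the bundles associated with representations of $G$ span the localized $K_T(X)$.

By (ii), $G$ acts freely on $M^{ss}$, the map $\mu$ is submersive along $\mu^{-1}(0)^{ss}$, and $M^{ss}\times E^*\subset N^{ss}_\theta$ contains all the semistable critical points. So $X$ is smooth, and by~\ref{mf} and Kn\"orrer periodicity in the form due to Isik, Shipman and Hirano~\cite{h},
\begin{equation}
\label{knorrer}
D^b_T(X)\simeq\MF(M^{ss}\times E^*)\simeq\MF(N^{ss}_\theta).
\end{equation}
The bundle associated with a representation $U$ corresponds to the restriction of the Koszul factorization $(U\otimes\Lambda^\bullet E^*\otimes\CO_N,\ \iota_\mu+c\wedge)$.

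We recall the formula for the $I$-function, cf.~\cite{ck2,w}. From now on $D_j$ and $e_k$ denote the $H\times T$-weights of $M$ and $E$. For such a weight $D$ with $H$-component $\chi$, and a cocharacter $\beta$ of $H$, put
$$[D]_\beta=\frac{\prod_{m\leq0}(D+mz)}{\prod_{m\leq\la\chi,\beta\ra}(D+mz)}.$$
Then for a tautological class $g$ we have
\begin{equation}
\label{I}
\int_Xg\,I_f=\frac1{|W|}\sum_\beta e^{\la s,\beta\ra}\int_{M\git H}g\,e^{\la s,\sigma\ra/z}f(\sigma+z\beta)\prod_j[D_j]_\beta\prod_k\frac{e_k}{[e_k]_\beta}\prod_\alpha\frac{\alpha}{[\alpha]_\beta}.
\end{equation}
Namely, the fixed quasimaps of type $\beta$ are cut out in $(M_{\beta\geq0}\cap M^{ss})/P_\beta$ by a section of $E_{\beta\geq0}$, and their virtual normal bundle is the moving part of $R\Gamma(\mathbb P^1,M-E-\on{Lie}G)$. One pushes forward to $M\git G$ and applies Martin's formula $\int_{M\git G}g=|W|^{-1}\int_{M\git H}g\prod_\alpha\alpha$ in its equivariant form~\cite{m,hp}. We define $\CZ_f(\CF;s)$ by~(\ref{charge}), with $a\in\on{Lie}T$ as in~\ref{charges}. In~\ref{residues} we use the point $(a,1)\in\on{Lie}\widetilde T$.

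\begin{thm}
\label{zero}
Assume (i)--(iii), and put $s=t+\pi\bi\det E$, where $\det E\in P^W$. Under~(\ref{knorrer}) we have $Z^\theta_f(\CF;t)=c\,\CZ_f(\CF;s)$, where $c\neq0$ depends only on $a$. Consequently $\pi_1(\CK)$ acts on $D^b_T(X)$, the central charges converge and continue along all paths in $\CK$, and the continuation of $\CZ_f(\CF)$ along a loop $\gamma$ is $\CZ_f(\Phi_\gamma\CF)$.
\end{thm}

\begin{proof}
Both sides are $R(T)$-linear in the class of $\CF$. By (iii) and the genericity of $a$, we may assume that $\CF$ is associated with a representation $U$. Then we can take $F=U\prod_k(1-e^{-2\pi\bi e_k})$. The weights of $E^*$ contribute the factors $\Gamma(1-e_k)$ to $\omega_f$, and
$$\Gamma(1-x)(1-e^{-2\pi\bi x})=2\pi\bi\,e^{-\pi\bi x}/\Gamma(x).$$
Hence
$$\omega_f(F;t)=\frac c{|W|}\,\frac{\prod_j\Gamma(D_j)}{\prod_k\Gamma(e_k)\prod_\alpha\Gamma(\alpha)}\,\Ch(U)\,f(\sigma)\,e^{-\la s,\sigma\ra}.$$
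By (ii), a basis of weights of $M$ whose cone contains $\theta$ is a basis of the lattice $P$. As $a$ is small, each contributing pole is therefore close to a lattice point $-\beta$. Replace $\sigma$ by $\sigma-\beta$. For $z=-1$ we have
$$\Gamma(D-\la\chi,\beta\ra)=\Gamma(1+D)\,[D]_\beta/D,$$
and the factors $\Gamma(1+\cdot)$ combine into $\widehat\Gamma_X$. So $\omega_f$ becomes $c\,g_\beta/\prod_jD_j$. Here $g_\beta$ is the integrand of the $\beta$-th term of~(\ref{I}) for $g=\widehat\Gamma_X\Ch(U)$, with the prefactor included; it is holomorphic near the poles in question. Finally,
$$\sum_{\sigma_0}\Res^\theta_{\sigma_0}\frac{g_\beta}{\prod_jD_j}=\int_{M\git H}g_\beta,$$
the sum being over the poles near $0$. For generic weights $a_j$ this is the fixed point formula on the toric variety $M\git H$, and both sides are continuous in the $a_j$. This proves the identity. The rest follows from Theorem~\ref{general}.
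\end{proof}

\section{The braid group action}
\label{proof}

We return to the notation of~\ref{chainsaw} and~\ref{potential}. The Chern roots of $V_l$ are denoted by $\sigma_x$, where $x$ runs over a set $S_l$.

\subsection{Proof of Theorem~\ref{main}.a)}
The representation $N$ is self-dual. Its nonzero weights are all the $\pm\sigma_x$ and certain differences $\sigma_x-\sigma_{x'}$. It follows that $t_0=0$, that every basis of weights is a basis of $P$, and that every $\lambda\in\Sigma$ is, up to sign, the indicator function of a nonempty subset of $\bigsqcup_lS_l$. Together with~\ref{chainsaw} and Proposition~\ref{critical}.a), this gives (i)--(iii) of~\ref{loci}.

Let the subset have $\beta_l$ elements in $S_l$. In $\eta_\lambda$ the weights of the $A_l$ cancel the roots, so
$$\eta_\lambda=\sum_l\bigl(\beta_l+\beta_l(d_{l+1}-\beta_{l+1})+\beta_{l+1}(d_l-\beta_l)\bigr)\equiv\sum_l\beta_l+\la\det E,\lambda\ra\pmod2.$$
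Thus in the coordinates $y=e^s$ the hyperplanes~(\ref{walls}) read $(-y)^\beta=1$. Hence $\CK_\ud\subset\CK$, and Theorem~\ref{zero} applies. The loop around $y_l=0$ lifts to a path in $\CV_\theta$, so it acts by $\det V_l^{-1}$.

All our functors commute with multiplication by the invariants $\on{Tr}A_l^k$. So they preserve the class of objects on which these invariants act nilpotently, which is the subcategory in the statement. \qed

\subsection{Proof of Theorem~\ref{main}.b)}
In the coordinates $\log(-y_l)$, the set $\mathsf B\cap\CK_\ud$ is a neighbourhood of $0$ with the hyperplanes $\beta^\perp$, $0<\beta\leq\ud$, removed. Putting back the hyperplanes which are not orthogonal to roots divides the fundamental group by the normal subgroup generated by the small loops around them. These loops act trivially, by Propositions~\ref{critical}.b) and~\ref{groupoid}.b).

In the finite case all the positive roots are $\leq\ud$, so the quotient is the pure braid group. The pure affine braid group is the fundamental group of the half-space $\re\sum_l\log(-y_l)<0$ with the hyperplanes of all the real roots removed. It maps to our quotient in the affine case. \qed

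\begin{prop}
\label{mirror}
In~(\ref{birk}) we have $P_1=1$, and the mirror map is
$$\tau(s)=\la s,\sigma\ra+\sum_{l\in I}\log(1+y_l)\bigl(c_1(V_{l+1})-c_1(V_l)+m_l\bigr),$$
where the $m_l$ are weights of $T$.
\end{prop}

\begin{proof}
We expand~(\ref{I}) for $f=1$ in powers of $z^{-1}$, leaving out $e^{\la s,\sigma\ra/z}$. Pair each nondiagonal weight $D$ of $A_l$ with the corresponding root $D'$, and each weight $D$ of $B_l$ with the weight $D'=D+\epsilon$ of $E$. As $z\to\infty$, the ratio $[D]_\beta/[D']_\beta$ tends to $1$ if $\la\chi,\beta\ra\geq0$, and to $D/D'$ otherwise. The weights of $p_l,q_l$ give the factors $[u_l+\sigma_x]_\beta[v_l-\sigma_x]_\beta$. Such a factor is $O(z^{-1})$ whenever $\beta_x\neq0$. For $\beta_x=k>0$ its leading term is $(-1)^{k-1}(v_l-\sigma_x)/(kz)$.

Thus modulo $z^{-2}$ only the $\beta$ with at most one nonzero coordinate contribute. Let $\Pi_x$ be the product of the weights $D_j$ containing $\sigma_x$ with coefficient $+1$. It vanishes on $M\git H$, since the corresponding coordinates have no common semistable zero. If $\beta_x<0$ is the only nonzero coordinate, the term is divisible by $\Pi_x$ and drops out. We get
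$$e^{-\la s,\sigma\ra/z}I_1=1+z^{-1}\sum_l\log(1+y_l)\,g_l+O(z^{-2}),$$
$$g_l=\sum_{x\in S_l}(v_l-\sigma_x)\prod_{x'\in S_l\setminus x}\frac{\epsilon+\sigma_{x'}-\sigma_x}{\sigma_{x'}-\sigma_x}\prod_{x'\in S_{l+1}}\frac{b_l+\sigma_{x'}-\sigma_x}{b_l+\epsilon+\sigma_{x'}-\sigma_x}.$$
The denominators here and below are cleared by the factor $\prod_ke_k\prod_\alpha\alpha$ of~(\ref{I}). Consider the rational function
$$\phi(\xi)=(v_l-\xi)\prod_{x\in S_l}\Bigl(1-\frac\epsilon{\xi-\sigma_x}\Bigr)\prod_{x'\in S_{l+1}}\Bigl(1+\frac\epsilon{\xi-\sigma_{x'}-b_l-\epsilon}\Bigr).$$
Its residues at the points $\sigma_x$ add up to $-\epsilon g_l$. Its residue at $\sigma_{x'}+b_l+\epsilon$ has numerator $\pm\epsilon\Pi_{x'}$, because $v_l-b_l-\epsilon=-u_{l+1}$, and so it drops out. Hence $-\epsilon g_l$ is the coefficient of $\xi^{-1}$ in the expansion of $\phi$ at infinity. This gives $g_l=c_1(V_{l+1})-c_1(V_l)+m_l$, where $m_l$ is an integral combination of $v_l,b_l,\epsilon$. It remains to compare with~(\ref{birk}), using $S=\on{Id}+O(z^{-1})$ and $S(\tau,z)1=1+\tau/z+O(z^{-2})$.
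\end{proof}

\subsection{Proof of Theorem~\ref{main}.c)}
In the finite case write $y_l=-\zeta_l/\zeta_{l+1}$, with $\zeta\in(\BC^*)^n$ defined up to a scalar, and put $\zeta_0=y_0=0$. The root hyperplanes become the diagonals $\zeta_i=\zeta_j$. By Proposition~\ref{mirror}, the coefficient of $c_1(V_l)$ in $\tau(s)$ is the logarithm of
$$y_l\,\frac{1+y_{l-1}}{1+y_l}=\frac{\zeta_{l-1}-\zeta_l}{\zeta_{l+1}-\zeta_l}.$$
The vectors $A_1^kp_1$, $0\leq k<d_1$, trivialize $V_1$, so $c_1(V_1)$ is a weight of $T$. Therefore
$$\CZ_1(\CF;s)=h(\zeta)\,\CJ(\CF;\tau_\zeta),$$
where $h$ is a product of powers of the $\zeta_l$ and the $\zeta_{l+1}-\zeta_l$, whose exponents are weights of $T$. The monodromy of $h$ along a loop $\gamma$ is the value at $e^{2\pi\bi a}$ of a character $\psi_\gamma$ of $T$, and $\gamma\mapsto\psi_\gamma$ is a homomorphism. On $\pi_1(\mathsf B\cap\CK_\ud)$ it factors through the pure braid group. We replace $\Phi_\gamma$ by $\Phi_\gamma\otimes\psi_\gamma^{-1}$. Then, by a), $\CJ(\CF;\tau_\zeta)$ continues along all paths in $\CK_\ud$, and its continuation along a loop $\gamma$ is $\CJ(\Phi_\gamma\CF;\tau_\zeta)$.

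The class $\tau_\zeta$ is invariant under the group $\on{Aff}$ of affine transformations of $\BC$. So all the branches of $\CJ$ are locally pulled back under the submersion $\CK_\ud\to\on{Conf}_n/\on{Aff}$. The fiber over $\zeta$ consists of the translates $\zeta+c$ which lie in $\CK_\ud$. For distinct $\zeta_i$, a nontrivial Laurent monomial in the $\zeta_i+c$ is a nonconstant function of $c$. Hence each fiber is a line with finitely many points removed; in particular, it is nonempty and connected. Every path in the base can therefore be lifted by using local sections and moving inside the fibers. So $\CJ(\CF;\tau_\zeta)$ continues along every path in $\on{Conf}_n$.

Finally, with the normalization $\zeta_n=1$, the complement to the diagonals in $\mathsf B$ is homotopy equivalent to $\on{Conf}_n$. Thus every pure braid is represented by a loop in $\mathsf B\cap\CK_\ud$, and we have computed the continuation along such loops. Theorem~\ref{main} is proved. \qed

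\section{On the approach through quantization}

Conjecture~5.6(b) of~\cite{fr}, a part of the construction proposed there, asserts that the quantized Zastava algebra $\CY_\ud$ has finite homological dimension in characteristic $p\gg0$. It fails for the conifold. We make no claim about the other parts of that conjecture.

\begin{prop}
\label{gldim}
For $n=3$ and $\ud=(0,1,1)$, the algebra $\CY=\CY_\ud$ has infinite homological dimension over any field $\mathsf k$ of characteristic different from $2$.
\end{prop}

\begin{proof}
In the notation of~\cite[Section~3]{fr}, $\CY$ is generated by $a_l=e_l$ and $b_l=p_lq_l$, $l=1,2$, with $[a_k,b_l]=\delta_{kl}b_l$. Put $r=[b_1,b_2]=p_1f_1q_2$ and $h=a_2-a_1-\frac12$. Then $r$ commutes with $b_1,b_2,h$. Multiplying the defining relation $e_1f_1+f_1e_2'+\frac12(p_2q_1+q_1p_2)=0$ by $p_1q_2$, we get
$$b_1b_2=rh,\qquad b_2b_1=r(h-1).$$
We use the PBW property proved in {\em loc.\ cit.}; since the group is a torus, the proof works in odd characteristic as well. It shows that $\CY$ is a domain, and is a free right module over $R=\mathsf k[r,h]$ with basis $a_1^mb_1^k$, $a_1^mb_2^{k+1}$, where $m,k\geq0$.

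Hence $Q=\CY/\CY b_2$ is a free right module over $\bar R=R/(rh)$, with basis $a_1^mb_1^k$. Let $L$ be the one-dimensional $\CY$-module killed by $a_1,h,b_1,b_2$. The resolution $\CY\stackrel{\cdot b_2}\longrightarrow\CY$ of $Q$ shows that $\Hom_\CY(Q,L)$ and $\Ext^1_\CY(Q,L)$ are one-dimensional, with $h\in\bar R$ acting by $0$ and $-1$ respectively, and that the higher groups vanish. View $\mathsf k$ as $\bar R/(r,h)$. The second module is supported away from the point $r=h=0$, so the change of rings spectral sequence gives
$$\Ext^i_\CY(Q\otimes_{\bar R}\mathsf k,L)\simeq\Ext^i_{\bar R}(\mathsf k,\mathsf k).$$
This is nonzero for all $i$, since $\bar R$ is singular at $r=h=0$.
\end{proof}

\end{document}
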